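\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Naturality of the contact invariant]{Naturality of the Ozsv\'ath-Szab\'o contact invariant under symplectic cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\hf{\widehat{HF}}
\newcommand\hfp{HF^+}
\newcommand\ZZ{\mathbb{Z}_2}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\s{\mathfrak{s}}
\newcommand\kk{\mathfrak{k}}
\newcommand\ttt{\mathfrak{t}}
\newcommand\En{\mathcal{E}}
\newcommand\cpb{\overline{\mathbb{CP}}{}^2}
\newcommand\x{\otimes}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
Suppose that $W$ is a strong symplectic cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$. We show that the map on $\hf$ in the canonical $spin^c$ structure takes $c(\xi_+)$ to $c(\xi_-)$, and that the maps in all other $spin^c$ structures of non-positive energy take $c(\xi_+)$ to zero. This answers a question of Hedden and Tovstopyat-Nelip. When $Y_-$ is disconnected we obtain a comultiplication, which extends Baldwin's theorem on products of monodromies to arbitrary strong cobordisms. We also treat twisted coefficients and weakly convex ends. The main geometric step shows that every symplectic cap, after a small deformation, is a Weinstein cobordism followed by a disk bundle.
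\end{abstract}

\maketitle

\section{Introduction}

In \cite{OS2}, Ozsv\'ath and Szab\'o attached to each closed contact 3-manifold $(Y,\xi)$ a class $c(\xi)\in\hf(-Y)$. This class vanishes for overtwisted structures and is non-zero for strongly fillable ones \cite{OS2}, \cite{Gh}. Its image $c^+(\xi)\in\hfp(-Y)$ is a strictly weaker invariant \cite{CM}. All Floer groups below have $\ZZ$ coefficients unless they are explicitly twisted, and 3-manifolds are connected unless we say otherwise.

Let $Y_g$ be the manifold with open book $(S,g)$, and let $c(S,g)$ be the corresponding contact class. Baldwin found the following relation among these classes \cite{B1}.

\begin{thm}[Baldwin]\label{thm:Baldwin}
There is a cobordism map $\hf(-Y_{hg})\to\hf(-Y_g)\x\hf(-Y_h)$ which sends $c(S,hg)$ to $c(S,g)\x c(S,h)$.
\end{thm}

This was later explained geometrically. Baldwin \cite{B2} and Baker, Etnyre and Van Horn-Morris \cite{BEV} built a Stein cobordism from $Y_g\sqcup Y_h$ to $Y_{hg}$, and by Wand's theorem \cite{Wa} it follows that tight monodromies form a monoid. For a cobordism $W$ from $Y_-$ to $Y_+$, write
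$$F_{W,\s}:\hf(-Y_+)\to\hf(-Y_-)$$
for the map obtained by turning $W$ around. Write $\kk$ for the canonical $spin^c$ structure of any symplectic or complex 4-manifold. Building on \cite{OS2}, \cite{Pl} and \cite{Gh}, Hedden and Tovstopyat-Nelip proved the following \cite[Theorem 1.3]{HT}.

\begin{thm}[Hedden--Tovstopyat-Nelip]\label{thm:Stein}
If $W$ is a Stein cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, then $F_{W,\kk}(c(\xi_+))=c(\xi_-)$, and $F_{W,\s}(c(\xi_+))=0$ for $\s\neq\kk$.
\end{thm}

They ask whether the contact class is natural under all strong symplectic cobordisms \cite[Question 1.4]{HT}; see \cite{Ii} for a recent account of this gap. Naturality is known for strong fillings \cite{Gh}, for capping off a binding component \cite{B3}, and for certain positive contact surgeries \cite{MT}. In monopole Floer homology it is a theorem of Echeverria \cite{Ec}, following Mrowka and Rollin \cite{MR}. The isomorphism between the two theories transfers non-vanishing statements, but it is not known to respect cobordism maps. We answer the question within Heegaard Floer homology.

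A \emph{strong cobordism} is a compact connected symplectic 4-manifold $(W,\omega)$ with $\partial W=-Y_-\sqcup Y_+$, together with a primitive $\lambda$ of $\omega$ near $\partial W$ which restricts to positive contact forms for $\xi_\pm$. It is \emph{exact} if $\lambda$ extends to a global primitive, and it is a \emph{cap} if $Y_+$ is empty. Cutting off $\lambda$ to a form $\tilde\lambda$ supported near $Y_-$ gives a class $[\omega,\lambda]=[\omega-d\tilde\lambda]\in H^2(W,Y_-;\R)$. If $\s$ agrees with $\kk$ on $Y_+$, lift $\s-\kk$ to $A\in H^2(W,Y_+)$ and define the \emph{energy}
$$\En(\s)=\langle A\cup[\omega,\lambda],[W,\partial W]\rangle .$$
This does not depend on the lift, since $\omega$ is exact on $Y_+$. If $\s$ and $\kk$ differ on $Y_+$, then $F_{W,\s}(c(\xi_+))=0$ for trivial reasons. Our main result is the following.

\begin{thm}\label{thm:Main}
Suppose that $W$ is a strong cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$. Then
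$$F_{W,\kk}(c(\xi_+))=c(\xi_-),$$
and $F_{W,\s}(c(\xi_+))=0$ whenever $\s\neq\kk$ and $\En(\s)\leq0$. This holds for every path in $W$ joining the basepoints. The same statements hold for $c^+$.
\end{thm}

On an exact cobordism $[\omega,\lambda]=0$, so we obtain:

\begin{cor}\label{cor:Exact}
Theorem \ref{thm:Stein} holds for all exact cobordisms. In particular, the sum of the maps $F_{W,\s}$ takes $c(\xi_+)$ to $c(\xi_-)$.
\end{cor}

The bound on the energy is sharp. Blow up a trivial cobordism, with exceptional sphere $E$. Then $\kk+PD[E]$ also induces the identity, and its energy is the area of $E$, which can be arbitrarily small.

Suppose now that $Y_-=Y_1\sqcup\dots\sqcup Y_m$. Removing neighborhoods of disjoint arcs from $Y_1$ to $Y_2,\dots,Y_m$ turns $W$ into a cobordism from $Y_1\#\cdots\#Y_m$. Together with the K\"unneth isomorphism, this gives a comultiplication
$$\mu_{W,\s}:\hf(-Y_+)\to\hf(-Y_1)\x\cdots\x\hf(-Y_m).$$

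\begin{thm}\label{thm:Comult}
For every strong cobordism $W$ from $(Y_1,\xi_1)\sqcup\dots\sqcup(Y_m,\xi_m)$ to $(Y_+,\xi_+)$ and every choice of arcs,
$$\mu_{W,\kk}(c(\xi_+))=c(\xi_1)\x\cdots\x c(\xi_m).$$
Moreover, $\mu_{W,\s}(c(\xi_+))=0$ whenever $\s\neq\kk$ and $\En(\s)\leq 0$.
\end{thm}

Applied to the cobordism of \cite{B2} and \cite{BEV}, this gives the statement of Theorem \ref{thm:Baldwin}. Further convex boundary components can be allowed by capping them off.

Both theorems rest on a structure theorem for caps. For closed manifolds, its analogue is due to Donaldson \cite{Do} and Giroux \cite{Gi}. Li and Mak showed that every contact 3-manifold has \emph{some} cap containing a Donaldson hypersurface \cite{LM}. We need to find one, with Weinstein complement, in an arbitrary cap.

\begin{thm}\label{thm:Divisor}
Suppose that $(X,\omega)$ is a cap of $(Y,\xi)$ and that $[\omega,\lambda]$ is rational. After attaching to $X$ a collar from the symplectization of $Y$, there is a closed connected symplectic surface $D\subset X$ with the following properties.
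\begin{enumerate}
\item $D$ is Poincar\'e dual to a positive multiple of $[\omega,\lambda]$, its genus is at least two, and $D\cdot D>0$.
\item For some tubular neighborhood $N$ of $D$, the complement $X\setminus\operatorname{int}N$ is a Weinstein cobordism from $(Y,\xi)$ to the Boothby-Wang contact structure on $-\partial N$.
\end{enumerate}
\end{thm}

We use this to show that the relative invariant of any cap is $\Phi c(\xi)$, where $\Phi$ is the basepoint action. Plamenevskaya \cite{Pl} and Ghiggini \cite{Gh} proved a related formula for specially constructed caps. The use of Donaldson's theory together with the adjunction inequality goes back to \cite{OS4}. The operator $\Phi$ has a kernel, but a connected sum with a fixed contact manifold recovers the lost information.

In Section \ref{sec:gen} we extend Theorem \ref{thm:Main} to twisted coefficients and to weakly convex ends. In Section \ref{sec:app} we prove the following consequences. The second generalizes a theorem of Plamenevskaya on Stein fillings \cite{Pl}.

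\begin{cor}\label{cor:Nonzero}
Let $W$ be as in Theorem \ref{thm:Comult}. If every $c(\xi_i)$ is non-zero then so is $c(\xi_+)$, and likewise for $c^+$. If $c^+(\xi_+)$ is in the image of $U^d$, then so is $c^+(\xi_1\#\cdots\#\xi_m)$.
\end{cor}

\begin{cor}\label{cor:Indep}
Suppose that a smooth cobordism carries exact symplectic structures from $\xi^i_-$ to $\xi^i_+$, for $i=1,\dots,r$, with distinct canonical $spin^c$ structures. If every $c(\xi_-^i)$ is non-zero, then the classes $c(\xi_+^i)$ are linearly independent.
\end{cor}

\section{Cobordism maps and the contact class}\label{sec:prelim}

Cobordism maps commute with the exact triangle
$$\cdots\to\hf\xrightarrow{\ \iota\ }\hfp\xrightarrow{\ U\ }\hfp\xrightarrow{\ \partial_*\ }\hf\to\cdots .$$
They therefore commute with $\Phi=\partial_*\circ\iota$. On the chain level, $\Phi$ is the coefficient of $U^1$ in the differential of $CF^-$. Note that $\Phi c(\xi)=\partial_*c^+(\xi)$ and $Uc^+(\xi)=0$.

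If $\partial X=-Y$, we remove a ball from $X$ to get a cobordism from $Y$ to $S^3$, and we set
$$\theta(X,\s)=F_{X,\s}(1)\in\hf(-Y).$$
The maps on $\hf$ depend on a path between basepoints, but those on $HF^\pm$ do not \cite[Corollary F]{Ze}. Since $1\in\hf(S^3)$ comes from $HF^-(S^3)$, the class $\theta(X,\s)$ is independent of the path.

Theorem \ref{thm:Stein} applies to Weinstein cobordisms, as these can be deformed to Stein cobordisms \cite{CE}. We also use the facts below. In them, $\Theta^+$ is the bottom generator of $\hfp(S^3)$ and $\Sigma$ is a closed surface of genus $g\geq2$.

\smallskip\noindent\textbf{(F1)} \cite{OS3} If $W=W_1\cup_Y W_2$, then $F_{W_1,\s_1}\circ F_{W_2,\s_2}$ is the sum of the maps $F_{W,\s}$ over all $\s$ restricting to $\s_1$ and $\s_2$. These $\s$ form an orbit of the image of $H^1(Y)\to H^2(W)$. There is only one if $H^1(W_i)\to H^1(Y)$ is onto for some $i$. Between torsion $spin^c$ structures, $F_{W,\s}$ shifts degree by $(c_1(\s)^2-2\chi-3\sigma)/4$.

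\smallskip\noindent\textbf{(F2)} \cite{OS3} If $\langle c_1(\s),E\rangle=\pm(2l+1)$ on the exceptional sphere of $W\#\cpb$, with $l\geq0$, then $F_{W\#\cpb,\s}=U^{l(l+1)/2}F_{W,\s}$. This holds for $\hfp$, and for $\hf$ with $U=0$.

\smallskip\noindent\textbf{(F3)} \cite{OS1}, \cite[Section 5]{OS4} Let $\s$ be a $spin^c$ structure on $\Sigma\times D^2$. If $|\langle c_1(\s),\Sigma\rangle|>2g-2$, then $\hf(\pm\Sigma\times S^1,\s)=0$. If equality holds, then $\hfp(\pm\Sigma\times S^1,\s)\cong\ZZ$, and the map to $\hfp(S^3)$ induced by $\Sigma\times D^2$ sends the generator to $\Theta^+$.

\smallskip\noindent\textbf{(F4)} \cite[Theorem 2.13, Remark 2.14]{Gh} If $Z$ is a strong filling of $(Y,\xi)$, then $F^+_{Z,\kk}(c^+(\xi))=\Theta^+$. If $c_1(\xi)$ is torsion, then $c^+(\xi)$ is homogeneous \cite{OS2}.

\smallskip\noindent\textbf{(F5)} Let $C$ be the 2-handle cobordism which caps off one binding component of an open book for $\xi$. If the binding is disconnected and the new open book supports $\xi'$, then $F^+_{C,\s_0}(c^+(\xi'))=c^+(\xi)$ for some $\s_0$ \cite[Theorem 1.2]{B3}. If the binding is connected and the page has genus at least two, then $c^+(\xi)$ is the image under $F_C^+$ of the generator of $\hfp$ of the resulting surface bundle in its canonical $spin^c$ structure \cite[Section 3]{OS2}.

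\smallskip\noindent\textbf{(F6)} Taking the connected sum of Heegaard diagrams at the basepoints identifies $\hf(-(Y\#Y'))$ with $\hf(-Y)\x\hf(-Y')$. Under this identification,
$$c(\xi\#\xi')=c(\xi)\x c(\xi'),\qquad \Phi=\Phi\x1+1\x\Phi,\qquad F_{W\natural(Y'\times I),\,\s\#\s'}=F_{W,\s}\x 1,$$
where $\natural$ denotes the sum along the basepoint paths and the last formula is on the summand $\s'$ of $\hf(-Y')$. For the first formula see \cite{OS2} or \cite[Section 4]{B1}. The second follows from the $\ZZ[U]$-linear K\"unneth equivalence for $CF^-$ \cite[Section 6]{OS1}. Modulo $U$, the triangle count defining that equivalence splits as a product of two continuation maps, so it induces the identification above. The third holds because the handles of $W$ are attached away from the basepoint, which the curves counted do not cross.

\begin{lem}\label{lem:Test}
There is a contact manifold $(Y',\xi')$ such that, for every $Y$, the map $z\mapsto\Phi(z\x c(\xi'))$ is injective on $\hf(-Y)$.
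\end{lem}

\begin{proof}
Let $\Sigma$ have genus two. Then $\Sigma\times D^2$ has a Stein structure with $\langle c_1,\Sigma\rangle=\pm2$: in the standard handle picture, stabilize the attaching circle, which has $tb=3$, twice with the same sign \cite[Section 11.2]{GS}. Let $(Y',\xi')$ be its boundary, and put $c'=c(\xi')$. By (F3) and (F4), $\iota c'$ generates a summand $\ZZ$ of $\hfp(-Y')$ on which $U=0$. Hence $\Phi c'=\partial_*\iota c'\neq0$. Since $\iota\Phi c'=0$ and $\iota c'\ne0$, the classes $c'$ and $\Phi c'$ are linearly independent. So $\Phi(z\x c')=\Phi z\x c'+z\x\Phi c'$ vanishes only if $z=0$.
\end{proof}

\section{Donaldson divisors in symplectic caps}\label{sec:Don}

As in \cite{Do} and \cite{Gi}, the surface $D$ will be the zero set of an approximately holomorphic section $s$ of a line bundle $L^k$, and the Weinstein function will be a perturbation of $-\log|s|$. The new difficulty is at the boundary. There $s$ must equal a prescribed section whose derivatives are unbounded on Donaldson's scale, and we obtain only an amount of transversality which decays polynomially in $k$. We compensate by making the collar K\"ahler, so that the errors there are exponentially small.

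\subsection{Peak sections}
By Gray's theorem we may take $\xi$ to be real analytic. Choose a real analytic complex structure on $\xi$ compatible with its orientation. This CR structure is integrable for dimension reasons, so $Y$ embeds as a strictly pseudoconvex hypersurface in a complex surface \cite{AF}. Let $\phi$ be a strictly plurisubharmonic defining function. The Liouville flow identifies a thin slab $\{|\phi|\leq a\}$, with the form $-d\phi\circ J$, with a region in the symplectization of $(Y,\xi)$. After multiplying $\phi$ by a small constant, this region lies below the graph of $\lambda|_Y$. Enlarge $X$ downward to contain it.

Now rescale $\omega$, $\lambda$ and $\phi$ by a large constant and discard the part below $\phi=-3$. We may then assume that $[\omega,\lambda]/2\pi$ is integral, and that $X$ has a K\"ahler collar $\{-3\leq\phi\leq3\}$ on which $\lambda=-d\phi\circ J$ and $d\phi\neq0$, with $Y=\{\phi=-3\}$. Extend $J$ to a compatible almost complex structure on $X$, and put $\phi=3$ outside the collar.

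There is a Hermitian line bundle $L$ with a connection of curvature $-i\omega$, and a unit section $u$ over the collar with $\nabla u=-i\lambda\x u$. The relative Chern class of $(L,u)$ lifts $[\omega,\lambda]/2\pi$. On $L^k$ write $\nabla=\nabla'+\nabla''$ for the complex linear and antilinear parts. All norms and distances are taken in the metric $k\,\omega(\cdot,J\cdot)$. We assume that $k$ is large, and $C$ denotes positive constants independent of $k$.

Let $\beta$ be a cutoff function equal to $1$ on $(-\infty,5/2]$ and to $0$ near $3$, and set
$$s_Y=\beta(\phi)\,e^{-k\phi}u^k.$$
On $\{\phi\leq5/2\}$ we have $\nabla s_Y=-2k\,\partial\phi\x s_Y$. So $s_Y$ is holomorphic there, and $|\nabla' s_Y|\geq\sqrt k\,e^{-k\phi}/C$. Everywhere, $|\nabla^js_Y|\leq Ck^{j/2}e^{-k\phi}$ for $j\leq3$.

For $p$ in $X_0=\{\phi\geq-2\}$ we define a peak section $\sigma_p$. Take coordinates $w\in\C^2$ centered at $p$ and unitary at $p$, and put $z=\sqrt k\,w$. Let $\chi$ be a cutoff function equal to $1$ on $\{|w|\leq r_0/2\}$ and supported in $\{|w|\leq r_0\}$. Here $r_0$ is small and independent of $p$ and $k$, and $\phi$ varies by less than $1/4$ on this ball.
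\begin{itemize}
\item If $\phi(p)>5/2$, take Darboux coordinates and let $\sigma_p=\chi e^{-|z|^2/4}$ in the radial gauge, as in \cite{Do}.
\item If $\phi(p)\leq5/2$, take holomorphic coordinates. Write $\phi=\operatorname{Re}h_p+|w|^2/4+O(|w|^3)$ with $h_p$ a holomorphic quadratic polynomial, and let $\sigma_p=\chi e^{kh_p}e^{-k\phi}u^k$. This is holomorphic where $\chi=1$, and its norm is $\chi e^{-k(|w|^2/4+O(|w|^3))}$.
\end{itemize}
Let $\sigma_{p,I}=z^I\sigma_p$ for the six monomials of degree at most two. These sections vanish on $\{\phi\leq-5/2\}$ and satisfy the following estimates. The first and third are the standard ones of \cite{Do}, and the second holds because only sections of the second kind are non-zero on $\{\phi\leq2\}$.

\smallskip\noindent\textbf{(P1)} The first three derivatives of $\sigma_{p,I}$, and $\sigma_{p,I}$ itself, are bounded by $Ce^{-d(p,\cdot)^2/C}$. The section $\nabla''\sigma_{p,I}$ and its first derivative are bounded by $Ck^{-1/2}e^{-d(p,\cdot)^2/C}$.

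\smallskip\noindent\textbf{(P2)} On $\{\phi\leq2\}$, the section $\nabla''\sigma_{p,I}$ and its first derivative are bounded by $Ce^{-k/C}$.

\smallskip\noindent\textbf{(P3)} On $B(p,1)$ the metric, $J$, $\nabla$ and $\sigma_{p,I}$ agree, up to $O(k^{-1/2})$ in $C^2$, with the flat model on $\C^2$, in which $\sigma_{p,I}=z^Ie^{-|z|^2/4}$.

\smallskip
Choose a maximal $1$-separated set $\mathcal L\subset X_0$. The closed unit balls about its points cover $X_0$, and a ball of radius $R\geq1$ contains at most $CR^4$ of its points. For coefficients $a=(a_{p,I})$ in the unit disk, put
$$\sigma_a=\sum_{p\in\mathcal L}\sum_I a_{p,I}\,\sigma_{p,I}.$$
Uniformly in $a$, we have $\|\sigma_a\|_{C^3}\leq C$ and $\|\nabla''\sigma_a\|_{C^1}\leq Ck^{-1/2}$. The last bound improves to $Ce^{-k/C}$ on $\{\phi\leq2\}$.

\subsection{Transversality}
For a section $s$ of $L^k$, the derivative $\nabla\nabla's$ at a point is a real linear map between 4-dimensional Euclidean spaces. Set
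$$\tau(s)=\min\{\,|s|+|\nabla's|,\ \ |\nabla's|+|\det\nabla\nabla's|\,\}.$$
Where $s$ is bounded by $m\geq1$ in $C^3$, the function $\tau(s)$ is $Cm^4$-Lipschitz. On sections bounded in $C^2$, it is also Lipschitz in $s$ for the $C^2$ norm.

The vanishing of $\tau(s)$ is a condition of real codimension greater than four. Reducing transversality to such a condition is an idea of Auroux \cite{Au}. We replace Donaldson's iteration by a random choice, taking the coefficients to be independent and uniformly distributed in the unit disk.

\begin{lem}\label{lem:Prob}
Let $s_0$ be any smooth section, let $x\in B(p,1)$, let $0<\kappa\leq1$ and $\delta>0$, and put $s=s_0+\kappa\sum_Ia_{p,I}\sigma_{p,I}$. The probability that $\tau(s)(x)\leq\delta$ is at most $C\kappa^{-6}\delta^{17/4}$.
\end{lem}

\begin{proof}
We may assume $\delta\leq1$. Identify $\C^6$ with the span of the $\sigma_{p,I}$. The map $v\mapsto(v(x),\nabla'v(x))\in\C^3$ has a uniformly bounded right inverse. This is clear in the flat model, and follows in general from (P3). So the probability that $|s|+|\nabla's|\leq\delta$ at $x$ is at most $C(\delta/\kappa)^6$.

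In the flat model, $v=((z_1-z_1(x))^2+(z_2-z_2(x))^2)\sigma_p$ satisfies $\nabla'v(x)=0$ and $|\det\nabla\nabla'v(x)|\geq1/C$. By (P3), a correction of size $O(k^{-1/2})$ gives an element $v\in\C^6$ with the same properties on $X$. On each real line in $\C^6$ parallel to $v$, the covector $\nabla's(x)$ is constant. On the same line, $\det\nabla\nabla's(x)$ is a quartic polynomial whose leading coefficient is at least $\kappa^4/C$ in absolute value. The set where this polynomial is at most $\delta$ in absolute value lies within $C(\delta/\kappa^4)^{1/4}$ of its four complex roots. The lines which meet the polydisk and on which $|\nabla's(x)|\leq\delta$ have measure at most $C(\delta/\kappa)^4$. By Fubini's theorem, the probability that $|\nabla's|+|\det\nabla\nabla's|\leq\delta$ at $x$ is at most $C\kappa^{-5}\delta^{17/4}$.
\end{proof}

\begin{lem}\label{lem:LLL}
There is $\delta_0>0$ such that, for every large $k$, some $a$ satisfies $\tau(\sigma_a)\geq\delta_0$ on $X_0$.
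\end{lem}

\begin{proof}
Let $\delta$ be small and $R=\log(1/\delta)$. For $q\in\mathcal L$, let $\sigma_a^q$ be the part of the sum $\sigma_a$ with $d(p,q)\leq R$. On $B(q,1)$ it differs from $\sigma_a$ in $C^2$ by at most $Ce^{-R^2/C}\leq\delta^2$.

Let $A_q$ be the event that $\tau(\sigma_a^q)\leq2\delta$ somewhere on the closed ball $B(q,1)$. Fix a $\delta$-net of this ball with at most $C\delta^{-4}$ points. If $A_q$ occurs, then $\tau(\sigma^q_a)\leq C\delta$ at a point of the net. Conditioning on the coefficients with $p\neq q$ and applying Lemma \ref{lem:Prob}, we see that $A_q$ has probability at most $C\delta^{1/4}$.

The event $A_q$ is mutually independent of the events $A_{q'}$ with $d(q,q')>2R$, and at most $CR^4$ events remain. Fix $\delta$, independently of $k$, so small that $e\cdot C\delta^{1/4}\cdot CR^4\leq1$. By the Lov\'asz local lemma \cite[Chapter 5]{AS}, there is an $a$ for which no $A_q$ occurs. Then $\tau(\sigma_a)\geq2\delta-C\delta^2\geq\delta$ on $X_0$.
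\end{proof}

Fix this $a$, and divide $X$ into three regions:
$$X_1=\{e^{-k\phi}\geq k\},\qquad X_2=\{e^{-k\phi}\leq k,\ \phi\leq 3/2\},\qquad X_3=\{\phi\geq3/2\}.$$

\begin{lem}\label{lem:Layer}
For some $b$, the section $s=s_Y+\sigma_a+k^{-1}\sigma_b$ satisfies $\tau(s)\geq k^{-250}$ on $X_2$.
\end{lem}

\begin{proof}
Put $\delta=k^{-250}$. Within distance $1/k$ of $X_2$ we have $e^{-k\phi}\leq2k$, so $s$ is bounded there by $k^3$ in $C^3$, and $\tau(s)$ is $Ck^{12}$-Lipschitz. The volume of $X$ is $O(k^2)$, so $X_2$ has a $(\delta k^{-13})$-net with at most $Ck^{54}\delta^{-4}$ points. By Lemma \ref{lem:Prob} with $\kappa=1/k$, the probability that $\tau(s)\leq2\delta$ at some point of the net is at most $Ck^{60}\delta^{1/4}<1$. For any $b$ outside this event, $\tau(s)\geq2\delta-C\delta/k\geq\delta$ on $X_2$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:Divisor}}
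Let $s$ be as in Lemma \ref{lem:Layer} and let $D=s^{-1}(0)$. Call a point \emph{bad} if $|\nabla''s|\geq|\nabla's|/5$ there. On $X_1$ we have $|s|\geq k-C$, $|\nabla's|\geq k^{3/2}/C-C$ and $|\nabla''s|\leq C$. So $X_1$ contains no zeros and no bad points.

For every other point $x$ there are numbers $\mu\leq1/2$ and $\epsilon$ such that
\begin{equation}\label{eqn:Control}
\tau(s)(x)\geq\mu,\qquad\|s\|_{C^3(B(x,\mu))}\leq\mu^{-1},\qquad\|\nabla''s\|_{C^1(B(x,\mu))}\leq\epsilon .
\end{equation}
On $X_2$, take $\mu=k^{-250}$ and $\epsilon=Ce^{-k/C}$. Near $X_3$, the section $s$ is within $C/k$ of $\sigma_a$ in $C^3$, so on $X_3$ we may take $\mu$ to be a small constant and $\epsilon=Ck^{-1/2}$. In both cases, \emph{$\epsilon$ is smaller than any fixed power of $\mu$ once $k$ is large}.

At a bad point $|\nabla's|\leq5\epsilon$, and so
\begin{equation}\label{eqn:Bad}
|s|\geq\mu/2,\qquad|\det\nabla\nabla's|\geq\mu/2.
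\end{equation}
In particular $|\nabla''s|<|\nabla's|$ along $D$. Thus $D$ is cut out transversely and is symplectic.

On $X\setminus D$, define $\psi=-\log|s|$ and a real 1-form $\lambda_s$ by $\nabla s/s=-d\psi-i\lambda_s$. Then $d\lambda_s=k\omega$. Near $Y$ we have $s=s_Y$, so $\lambda_s=k\lambda$ and $\psi=k\phi$ there. Let $Z$ be the Liouville vector field of $\lambda_s$. Its metric dual is $Z^\flat=\lambda_s\circ J$, which gives
\begin{equation}\label{eqn:Z}
Z^\flat=\operatorname{Re}\frac{\nabla''s-\nabla's}{s},\qquad \zeta:=Z^\flat-d\psi=2\operatorname{Re}\frac{\nabla''s}{s}.
\end{equation}
At a point which is not bad, it follows that $Z\neq0$ and $|\zeta|\leq|Z|/2$. We now modify $\psi$ so that the second inequality holds everywhere.

Let $x$ be bad. By \eqref{eqn:Control} and \eqref{eqn:Bad}, $|s|\geq\mu/4$ on $B(x,\mu^2/4)$. On this ball, \eqref{eqn:Z} gives $|\nabla^2Z|\leq\mu^{-C}$ and $|\zeta|+|\nabla\zeta|\leq\mu^{-C}\epsilon$. At $x$ itself, $|Z|\leq\mu^{-C}\epsilon$, and $\nabla Z^\flat$ differs from $-\operatorname{Re}(s^{-1}\nabla\nabla's)$ by at most $\mu^{-C}\epsilon$. So $\nabla Z(x)$ has an inverse of norm at most $\mu^{-C}$, by \eqref{eqn:Bad}.

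The inverse function theorem now yields a constant $M$, independent of $x$ and $k$, with the following properties. The field $Z$ has a zero $q$ with $d(x,q)\leq\mu^{-M}\epsilon$, and on the ball about $q$ of radius $r=\mu^M$ we have
\begin{equation}\label{eqn:Ball}
s\neq0,\qquad|Z|\geq\mu^M d(q,\cdot),\qquad|\zeta|+|\nabla\zeta|\leq\mu^{-M}\epsilon .
\end{equation}
If one zero $q$ arises from several bad points, keep the largest value of $\mu$. Each ball $B(q,r)$ contains only one zero of $Z$, so the balls $B(q,r/3)$ are disjoint. The balls $B(q,r/6)$ contain all the bad points.

For each $q$, let $\ell$ be the linear function in normal coordinates at $q$ with $d\ell(q)=\zeta(q)$. Let $\chi_q$ be a cutoff function equal to $1$ on $B(q,r/6)$ and supported in $B(q,r/3)$, with $|d\chi_q|\leq C/r$. Define $\psi'=\psi+\sum_q\chi_q\ell$. By \eqref{eqn:Ball}, on $B(q,r/6)$ we have
$$|Z^\flat-d\psi'|=|\zeta-d\ell|\leq C\mu^{-M}\epsilon\,d(q,\cdot).$$
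On the rest of $B(q,r/3)$ we have $|Z^\flat-d\psi'|\leq C\mu^{-M}\epsilon$, while $|Z|\geq\mu^{2M}/6$. As $\epsilon$ is much smaller than $\mu^{3M}$, we conclude that
$$|Z^\flat-d\psi'|\leq|Z|/2\quad\text{on all of }X\setminus D.$$
Hence $d\psi'(Z)\geq|Z|^2/2$ and $|Z|/2\leq|d\psi'|\leq3|Z|/2$. The critical points of $\psi'$ are therefore the points $q$. They are non-degenerate by \eqref{eqn:Ball}, and $Z$ is gradient-like for $\psi'$.

The function $\psi'$ equals $k\phi$ on $\{\phi\leq-5/2\}$ and is at least $-5k/2-1$ elsewhere, so its minimum level is $Y$. It equals $\psi$ near $D$. For small $t>0$, the set $N=\{|s|\leq t\}$ is a tubular neighborhood of $D$, and $(X\setminus\operatorname{int}N,\lambda_s,\psi')$ is a Weinstein cobordism.

To identify its convex end we follow \cite{Gi}. Let $\pi:\mathbb S\to X$ be the unit circle bundle of $L^k$, and let $\vartheta$ be the connection form, normalized so that $(s/|s|)^*\vartheta=\lambda_s$. Since $s$ vanishes transversely, the sets
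$$P^{t'}=\{v\in\mathbb S: s(\pi v)=t'v\},\qquad0\leq t'\leq t,$$
form a smooth family of closed manifolds. For $t'>0$, the pair $(P^{t'},\vartheta)$ is the level set $\{|s|=t'\}$ with the contact form $\lambda_s$. For $t'=0$ it is $\mathbb S|_D$ with a connection form of curvature $k\omega|_D$, which is a Boothby-Wang form. Gray's theorem identifies the contact structures.

It remains to check (1). The class of $D$ is dual to $k[\omega,\lambda]/2\pi$, and Stokes' theorem gives $[\omega,\lambda]^2=\int_X\omega^2+\int_Y\lambda\wedge d\lambda>0$. So $D\cdot D$ is positive and grows like $k^2$. The connected manifold $X\setminus\operatorname{int}N$ is built from $\partial N$ by attaching handles of index at least two, so $D$ is connected. Finally, $2g(D)-2=D\cdot D-\langle c_1(X),D\rangle$ is positive for large $k$. \qed

\section{Naturality under strong cobordisms}\label{sec:Nat}

We first compute $\theta$ for disk bundles, then for all caps, and then deduce Theorems \ref{thm:Main} and \ref{thm:Comult}.

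\subsection{Disk bundles}
Fix $g\geq2$. For $n\geq0$, let $Z_n$ and $N_n$ be the disk bundles over a surface of genus $g$ with Euler numbers $-n$ and $n$. Denote their zero sections by $S_n$ and $D_n$, and put $P_n=\partial Z_n=-\partial N_n$. The union $Z_n\cup N_n$ is a ruled complex surface in which $S_n$ and $D_n$ are holomorphic sections.

For $n\geq1$, blow up a point of $D_n$. The fiber through that point becomes the union of the exceptional curve $E$ and a second exceptional curve $E'$, which meets $S_n$. Blowing down $E'$ gives $Z_{n-1}\cup N_{n-1}$. The blown-up surface is thus $Z_n\cup C_n\cup N_{n-1}$, where $C_n$ is the trace of a 2-handle attached along a fiber of $P_n$, and
\begin{align*}
C_n\cup N_{n-1}&=N_n\#\cpb, & [D_{n-1}]&=[D_n]-[E],\\
Z_n\cup C_n&=Z_{n-1}\#\cpb, & [S_{n-1}]&=[S_n]+[E'].
\end{align*}
On each of these four manifolds a $spin^c$ structure is determined by the values of $c_1$ on the surfaces shown. The class $c_1(\kk)$ takes the values $2-2g+n$ on $D_n$, $2-2g-n$ on $S_n$, and $1$ on $E$ and $E'$.

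For $n\geq1$, the Boothby-Wang structure $\xi_n$ on $P_n$ is strongly filled by $Z_n$, with $S_n$ symplectic. It is supported by an open book whose binding consists of $n$ fibers, whose page has genus $g$, and whose monodromy is the product of the right-handed boundary twists \cite{EO}, \cite{CDK}. Capping off one binding component gives the corresponding open book on $P_{n-1}$, or the product fibration if $n=1$, and the associated cobordism is $C_n$. Let $c_n^+=c^+(\xi_n)$ for $n\geq1$, and let $c_0^+$ be the generator of $\hfp(-P_0,\kk)$.

\begin{lem}\label{lem:Capoff}
For $n\geq1$, we have $F^+_{C_n,\kk}(c^+_{n-1})=c_n^+$.
\end{lem}

\begin{proof}
The cobordism $C_1$ is built on $P_0$ by attaching a 2-handle along a curve dual to the fiber surface. So a $spin^c$ structure on $C_1$ is determined by its restriction to $P_0$, and the case $n=1$ follows from (F5).

Let $n\geq2$, and let $\s_0$ be given by (F5). We must show that $\s_0=\kk$. By (F1) and (F4), the $spin^c$ structure $\ttt$ on $Z_n\cup C_n$ which restricts to $\kk$ and $\s_0$ sends $c^+_{n-1}$ to $\Theta^+$. Since $Uc^+_{n-1}=0$, (F2) forces $\langle c_1(\ttt),E'\rangle=\pm1$. The induced structure $\ttt'$ on $Z_{n-1}$ then sends $c_{n-1}^+$ to $\Theta^+$, and
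$$\langle c_1(\ttt'),S_{n-1}\rangle=2-2g-n\pm1.$$
By (F4), the structure $\kk$ on $Z_{n-1}$ also sends the homogeneous class $c^+_{n-1}$ to $\Theta^+$. Comparing degrees gives $c_1(\ttt')^2=c_1(\kk)^2$, so $|2-2g-n\pm1|=|2-2g-n+1|$. The sign is therefore $+$, and $\ttt=\kk$.
\end{proof}

\begin{lem}\label{lem:Disk}
For $n\geq0$, we have $\theta(N_n,\kk)=\partial_*c_n^+$. If $\langle c_1(\s),D_n\rangle<2-2g+n$, then $\theta(N_n,\s)=0$.
\end{lem}

\begin{proof}
Let $n=0$. The vanishing statement is part of (F3). The generator of $\hfp(P_0,\kk)$ is killed by $U$, so it comes from $\hf$. By (F3), the map $\hf(P_0,\kk)\to\hf(S^3)$ induced by $N_0$ is then non-zero. By duality \cite{OS3}, $\theta(N_0,\kk)\neq0$. On the other hand, $\iota\theta(N_0,\kk)=F^+_{N_0,\kk}(\Theta^+)=0$, because $\Theta^+$ is in the image of $U$ and $U$ vanishes on $\hfp(-P_0,\kk)$. The kernel of $\iota$ is spanned by $\partial_*c_0^+$, so $\theta(N_0,\kk)=\partial_*c_0^+$.

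Now let $n\geq1$ and suppose that $\langle c_1(\s),D_n\rangle\leq2-2g+n$. Extend $\s$ to $\s'$ on $N_n\#\cpb$ with $\langle c_1(\s'),E\rangle=1$. Then $\theta(N_n,\s)=\theta(N_n\#\cpb,\s')$ by (F2). Moreover, $\langle c_1(\s'),D_{n-1}\rangle\leq2-2g+(n-1)$, with equality exactly when $\s'=\kk$. By induction and Lemma \ref{lem:Capoff},
\begin{equation}\label{eqn:Step}
F_{C_n,\s'}(\theta(N_{n-1},\s'))=\begin{cases}\partial_*c_n^+&\text{if }\s=\kk,\\0&\text{otherwise.}\end{cases}
\end{equation}
If $n\geq2$, then $H^1(N_{n-1})\to H^1(P_{n-1})$ is onto. The left side is then $\theta(N_n\#\cpb,\s')$ by (F1), and we are done.

If $n=1$, the left side of \eqref{eqn:Step} is the sum over $j\in\mathbb Z$ of $\theta(N_1\#\cpb,\s'_j)$, where $\s'_j=\s'+jPD[D_0]$. We have $c_1(\s_j')^2=c_1(\s')^2+4j\langle c_1(\s'),D_0\rangle$ and $\langle c_1(\s'),D_0\rangle<0$, so the terms lie in distinct degrees. When $\s\neq\kk$ they must all vanish, which proves the vanishing statement. When $\s=\kk$, the class $c_1(\s'_j)$ takes the values $1+2j$ on $E$ and $3-2g+2j$ on $D_1$. By (F2) only $j=0$ and $j=-1$ can contribute, and the term $j=-1$ is zero by the vanishing statement just proved.
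\end{proof}

\subsection{Caps}

\begin{thm}\label{thm:Cap}
If $X$ is any cap of $(Y,\xi)$, then $\theta(X,\kk)=\Phi c(\xi)$. If $\s\neq\kk$ and $\En(\s)\leq0$, then $\theta(X,\s)=0$.
\end{thm}

\begin{proof}
Fix $\s$ with $\En(\s)\leq0$, allowing $\s=\kk$. The classes $\Omega\in H^2(X,Y;\R)$ with $\langle(\s-\kk)\cup\Omega,[X,Y]\rangle\leq0$ form a set defined by a rational linear inequality, so rational classes are dense in it. By adding to $\omega$ a small closed form supported in the interior, we may therefore assume that $[\omega,\lambda]$ is rational and still $\En(\s)\leq0$. This does not change $\kk$.

By Theorem \ref{thm:Divisor}, $X=V\cup N_n$ for some $n\geq1$ and $g\geq2$, where $V$ is a Weinstein cobordism from $(Y,\xi)$ to $(P_n,\xi_n)$. Since $H^1(N_n)\to H^1(P_n)$ is onto, $\s$ is determined by its restrictions to the two pieces, and
$$\theta(X,\s)=F_{V,\s}(\theta(N_n,\s)).$$
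The surface $D_n$ is symplectic, so $\langle c_1(\kk),D_n\rangle=2-2g+n$. The difference $\langle c_1(\s)-c_1(\kk),D_n\rangle$ is a positive multiple of $\En(\s)$. If $\En(\s)<0$, then $\theta(N_n,\s)=0$ by Lemma \ref{lem:Disk}. If $\En(\s)=0$, then $\s=\kk$ on $N_n$, and the same lemma gives
$$\theta(X,\s)=F_{V,\s}(\Phi c(\xi_n))=\Phi F_{V,\s}(c(\xi_n)).$$
By Theorem \ref{thm:Stein}, this is $\Phi c(\xi)$ if $\s=\kk$ and zero otherwise.
\end{proof}

\subsection{Completing the proofs of Theorems \ref{thm:Main} and \ref{thm:Comult}}
We need to take connected sums within the symplectic category.

\begin{lem}\label{lem:Arc}
Let $W$ be a strong cobordism, and let $\Gamma$ be an arc joining two different components of its concave end. Then $W=H\cup W'$, where $H$ is a Weinstein 1-handle cobordism with core isotopic to $\Gamma$ and $W'$ is a strong cobordism. In the concave end of $W'$, the two components are replaced by their contact connected sum. Restriction identifies the $spin^c$ structures on $W$ and $W'$, and preserves $\kk$ and the energy.
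\end{lem}

\begin{proof}
Isotope $\Gamma$ to follow the Liouville field near its ends. Let $H_0$ be the model Weinstein cobordism obtained by attaching a 1-handle to a collar of $Y_-$ at these two points. Arcs are isotropic and their symplectic normal bundles are trivial. So the neighborhood theorem extends the identification of thin collars of $Y_-$ to a symplectomorphism from a neighborhood of $Y_-\cup(\text{core})$ in $H_0$ to a neighborhood of $Y_-\cup\Gamma$ in $W$. The first neighborhood contains a thinner 1-handle cobordism, and we let $H$ be its image.

The Liouville form of $H$ makes $W'$ a strong cobordism. It extends $\lambda$, so the relative class of $W'$, viewed in $H^2(W,H;\R)$, maps to $[\omega,\lambda]$. Finally, $H^2(W)\to H^2(W')$ is an isomorphism, because $\Gamma$ has codimension three and has infinite order in $H_1(W,\partial W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
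Let $\En(\s)\leq0$. Put $\varepsilon=1$ if $\s=\kk$ and $\varepsilon=0$ otherwise. We first show that
\begin{equation}\label{eqn:Weak}
\Phi F_{W,\s}(c(\xi_+))=\varepsilon\,\Phi c(\xi_-).
\end{equation}
Choose a cap $X_+$ of $(Y_+,\xi_+)$ \cite{EH}. After rescaling $X_+$ and inserting a piece of the symplectization, $X=W\cup X_+$ is a cap of $(Y_-,\xi_-)$. By Theorem \ref{thm:Cap} for $X_+$ and by (F1),
$$\Phi F_{W,\s}(c(\xi_+))=F_{W,\s}(\theta(X_+,\kk))=\sum_{\ttt}\theta(X,\ttt),$$
where $\ttt$ runs over the structures restricting to $\s$ on $W$ and to $\kk$ on $X_+$. For each of them, $\ttt-\kk$ comes from a class in $H^2(X,X_+)=H^2(W,Y_+)$ which lifts $\s-\kk$. Hence $\En(\ttt)=\En(\s)\leq0$. The canonical structure of $X$ occurs in the sum exactly when $\s=\kk$. So \eqref{eqn:Weak} follows from Theorem \ref{thm:Cap} for $X$.

Now let $(Y',\xi')$ be as in Lemma \ref{lem:Test}, and let $\gamma$ be the basepoint path in $W$. Join the convex ends of $W$ and of a trivial cobordism $Y'\times I$ by a Weinstein 1-handle attached at the basepoints. Apply Lemma \ref{lem:Arc} to the arc which runs up $\gamma$, across this handle, and down $Y'\times I$. The result is a strong cobordism from $\xi_-\#\xi'$ to $\xi_+\#\xi'$ whose underlying manifold is $W\natural(Y'\times I)$. The structure $\s\#\kk$ on it has energy $\En(\s)$, and it is canonical exactly when $\s$ is. Applying \eqref{eqn:Weak} to this cobordism and using (F6), we get
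$$\Phi\big(F_{W,\s}(c(\xi_+))\x c(\xi')\big)=\varepsilon\,\Phi\big(c(\xi_-)\x c(\xi')\big).$$
By Lemma \ref{lem:Test}, $F_{W,\s}(c(\xi_+))=\varepsilon\,c(\xi_-)$. Applying $\iota$ gives the statement for $c^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Comult}]
Applying Lemma \ref{lem:Arc} to each arc in turn gives a strong cobordism from $\xi_1\#\cdots\#\xi_m$ to $\xi_+$. Now use Theorem \ref{thm:Main} and (F6).
\end{proof}

\section{A generalization of Theorem \ref{thm:Main}}\label{sec:gen}

\subsection{Twisted coefficients}
Let $\Lambda$ be the Novikov field over $\ZZ$ in a variable $t$. A closed 2-form $\eta$ on $Y$ defines a group $\hf(-Y;\Lambda_\eta)$ and a contact class $c(\xi;\eta)$ \cite{OS5}. A closed 2-form $\eta$ on $W$ defines maps $F_{W,\s;\eta}$, which commute with $\Phi$. The classes and maps are defined up to powers of $t$, and we write $\doteq$ for equality up to such a power. We use the following facts.

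\smallskip\noindent\textbf{(T1)} \cite[Section 3]{JZ} The composition law (F1) holds up to $\doteq$, for suitable representatives of the terms. If $\eta$ vanishes near $\partial W$, the term for $\s$ is $t^{\langle(\s-\s_0)\cup\eta,[W,\partial W]\rangle}F_{W,\s}$, where $\s_0$ is any fixed structure in the sum.

\smallskip\noindent\textbf{(T2)} Theorem \ref{thm:Stein} holds with $\Lambda_\eta$ coefficients, up to $\doteq$. For Legendrian surgeries this is \cite[Theorem 3.6]{GV}. A 1-handle changes the Heegaard diagram by a connected sum, at the basepoint, with the standard diagram for $S^1\times S^2$. We may assume that $\eta$ vanishes on the handle, so the untwisted calculation of \cite{HT} applies.

\smallskip\noindent\textbf{(T3)} \cite{Et}, \cite{El} Every contact manifold has a Legendrian surgery cobordism $C$ to a rational homology sphere. If $C$ is attached to a weakly convex boundary, the symplectic form extends over $C$, and it can be deformed near the new boundary to make that boundary strongly convex.

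\smallskip
The identities in (F6) also hold when $\eta$ is zero on the second summand, for the same reasons as before.

\begin{thm}\label{thm:Twisted}
Let $W$ be a strong cobordism and let $\eta$ be any closed 2-form on $W$. Then $F_{W,\kk;\eta}(c(\xi_+;\eta))\doteq c(\xi_-;\eta)$. If $\s\neq\kk$ and $\En(\s)\leq0$, then $F_{W,\s;\eta}(c(\xi_+;\eta))=0$.
\end{thm}

\begin{proof}
First consider a cap $X=V\cup N_n$, as in the proof of Theorem \ref{thm:Cap}, with a closed form $\eta$. The map $H^2(N_n;\R)\to H^2(P_n;\R)$ is zero, so we may assume that $\eta$ vanishes near $P_n$. Then the twisted invariant of $(N_n,\s)$ is $\theta(N_n,\s)$, up to a power of $t$. Since $\pi_1(P_n)\to\pi_1(V)$ is onto, we may also prescribe the part of the basepoint path which lies in $V$. Lemma \ref{lem:Disk}, (T1) and (T2) now show that $F_{X,\kk;\eta}(1)\doteq\Phi c(\xi;\eta)$, and that $F_{X,\s;\eta}(1)=0$ if $\s\ne\kk$ and $\En(\s)\leq0$.

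Given $W$, choose the cap $X_+$ to begin with a cobordism $C$ as in (T3). The form $\eta$ extends over $C$, since $H^3(C,Y_+)=0$. It is exact on the other end of $C$, so it extends over $X_+$. In the sum over $\ttt$ in the proof of \eqref{eqn:Weak}, only the canonical term can be non-zero. So \eqref{eqn:Weak} holds with twisted coefficients, up to $\doteq$.

Finally, arrange that $\eta$ vanishes near $\gamma$ and extend it by zero over $Y'\times I$. For some real $r$ we obtain $\Phi(z\x c(\xi'))=0$, where $z=F_{W,\s;\eta}(c(\xi_+;\eta))+\varepsilon t^rc(\xi_-;\eta)$. As $c(\xi')$ and $\Phi c(\xi')$ are linearly independent, $z=0$.
\end{proof}

\subsection{Weakly convex ends}
The next theorem extends the non-vanishing theorem for weak fillings \cite{OS5}, which is the case $Y_-=S^3$.

\begin{thm}\label{thm:WeakEnd}
Suppose that $(W,\omega)$ is strongly concave along $(Y_-,\xi_-)$, and that $\omega$ is positive on $\xi_+$. Let $\eta=\omega-d\tilde\lambda$. Then
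$$F_{W,\kk;\eta}(c(\xi_+;\eta))\doteq c(\xi_-)+\sum_{r>0}t^rx_r,$$
where the sum is finite and $x_r\in\hf(-Y_-)$. In particular, if $c(\xi_-)\neq0$, then $c(\xi_+;\eta)\neq0$ and $\xi_+$ is tight.
\end{thm}

\begin{proof}
Use (T3) to make $W\cup C$ a strong cobordism from $(Y_-,\xi_-)$ to a rational homology sphere $(Y'',\xi'')$. Extend $\eta$ to a form which vanishes near $Y''$ and represents $[\omega,\lambda]$. By (T2) and (T1),
$$F_{W,\kk;\eta}(c(\xi_+;\eta))\doteq F_{W,\kk;\eta}\,F_{C,\kk;\eta}(c(\xi''))\doteq\sum_\ttt t^{\En(\ttt)}F_{W\cup C,\ttt}(c(\xi'')),$$
where $\ttt$ runs over the structures restricting to $\kk$ on both $W$ and $C$. Only finitely many terms are non-zero \cite{OS3}. By Theorem \ref{thm:Main}, the terms with $\En(\ttt)\leq0$ add up to $c(\xi_-)$.
\end{proof}

\section{Non-vanishing and linear independence}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:Nonzero}]
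The statement about $c$ is immediate from Theorem \ref{thm:Comult}. By Lemma \ref{lem:Arc} and Theorem \ref{thm:Main}, there is a $U$-equivariant map taking $c^+(\xi_+)$ to $c^+(\xi_1\#\cdots\#\xi_m)$. This gives the statement about $U^d$.

It remains to show that the non-vanishing of $c^+$ is preserved by connected sums, a point left open in \cite[Section 5]{B1}. The complex $CF^+(-Y)$ is obtained from $CF^{\leq0}(Y)$ by applying $\mathrm{Hom}_{\ZZ[U]}(-,\ZZ[U,U^{-1}]/\ZZ[U])$. The target is an injective module, so this functor commutes with taking homology. Thus $c^+(\xi)\neq0$ if and only if there is a cycle in $CF^{\leq0}(Y)$ whose reduction modulo $U$ pairs to $1$ with $c(\xi)$. By the K\"unneth formula and (F6), the tensor product of such cycles for the $\xi_i$ is such a cycle for their connected sum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Indep}]
Let $\kk_i$ be the canonical structures. By Corollary \ref{cor:Exact}, $F_{W,\kk_i}$ sends $c(\xi_+^i)$ to $c(\xi_-^i)\neq0$, and it sends $c(\xi_+^j)$ to zero for $j\neq i$.
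\end{proof}

We have not treated integer coefficients. Theorem \ref{thm:Divisor} does not involve coefficients, so that extension would require only signed versions of the Floer-theoretic arguments above. It would also be interesting to know whether Theorem \ref{thm:Divisor} leads to a similar naturality theorem for the contact class in instanton homology.

\end{document}
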